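# Every soliton collision for the quartic gKdV equation is inelastic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Martel and Merle that the quartic gKdV equation has no pure multi-soliton, for any number of solitons and any speeds. More precisely, every collision leaves mass behind the ray of speed $c_N/3$, where $c_N$ is the smallest ingoing speed. For a general smooth nonlinearity, we show that a stable soliton of any size collides elastically with at most finitely many slower stable solitons, unless the equation coincides on its range with the KdV, mKdV or Gardner equation.

## 1. Introduction

Consider
$$u_t+(u_{xx}+f(u))_x=0,\qquad f\in C^\infty(\mathbb R),\quad f(u)=u^p+O(u^{p+1}),\quad p\in\{2,3,4\}.\tag{1.1}$$
Let $F(s)=\int_0^sf$. Let $Q_c$ be the positive even $H^1$ solution of $Q''+f(Q)=cQ$, which exists for $c$ in a maximal interval $(0,c_*)$. We call $c\in(0,c_*)$ *admissible* if $\frac d{dc}\int Q_c^2>0$. For $f(u)=u^4$, every $c>0$ is admissible.

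Given admissible speeds $c_1>\dots>c_N$ and positions $x_j$, an *ingoing $N$-soliton* is a solution such that
$$\Big\|u(t)-\sum_{j=1}^NQ_{c_j}(\cdot-c_jt-x_j)\Big\|_{H^1}\to0\qquad(t\to-\infty).$$
*Outgoing* multi-solitons are defined in the same way at $+\infty$. A *pure multi-soliton* is an ingoing $N$-soliton, $N\ge2$, which is also outgoing, possibly with a different number of solitons and different speeds. The collision of $Q_{c_1}$ and $Q_{c_2}$ is *elastic* if the ingoing 2-soliton is outgoing with the same speeds. Collisions are elastic for the integrable nonlinearities $f(u)=Au^2+Bu^3$.

### Previous results

For $f(u)=u^4$, Martel and Merle proved inelasticity when $c_2/c_1$ is close to $0$ [MM3] or to $1$ [MM4]. In [MM5] they excluded pure multi-solitons under the condition
$$\sum_{j=2}^N(1-c_j/c_1)^2<\tfrac1{16},$$
which means $c_2/c_1>3/4$ when $N=2$. They conjectured there that no condition on the speeds is needed.

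For general $f$, they proved in [MM2] that both solitons survive when $c_1$ is any admissible speed and $c_2\ll c_1$, and left open whether this collision is elastic. Muñoz [Mu] proved inelasticity for $c_2\ll c_1\ll1$, assuming $f^{(q)}(0)\ne0$ for some $q\ge4$. To my knowledge, these are the best previous results.

### New results

**Theorem 1.** *Let $f(u)=u^4$, and let $u$ be any ingoing $N$-soliton with $N\ge2$. Then*
$$\limsup_{t\to+\infty}\int_{x<\sigma t}u^2(t,x)\,dx>0\tag{1.2}$$
*for $\sigma=c_N/3$. If $c_{N-1}\ge\frac32c_N$, then (1.2) holds for every $\sigma>0$. The quartic gKdV equation has no pure multi-soliton.*

For general $f$, the relevant quantity is
$$H(s)=f'(s)-\frac{6f(s)}s+\frac{12F(s)}{s^2}.$$
A monomial $s^q$ in $f$ contributes $\frac{(q-2)(q-3)}{q+1}s^{q-1}$ to $H$, so $H(s)=O(s^3)$. Moreover, $H$ vanishes on an interval $(0,s_0]$ exactly when $f(s)=As^2+Bs^3$ there.

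**Theorem 2.** *Let $c_1$ be admissible, and suppose that $f$ is not of the form $As^2+Bs^3$ on $[0,Q_{c_1}(0)]$. Let $E(c_1)$ be the set of admissible $c_2<c_1$ for which the collision is elastic.*

1. *The set $E(c_1)$ is finite. In particular, the collision is inelastic for all sufficiently small $c_2$.*
2. *If $H\le0$ on $(0,Q_{c_1}(0)]$, as for $f=u^2-u^4$ or $f=u^3-u^5$, then $E(c_1)$ is empty.*
3. *If $p\in\{2,3\}$ and $f^{(q)}(0)\neq0$ for some $q\ge4$, then $E(c_1)$ is empty for all sufficiently small $c_1$.*

For smooth $f$ and positive solitons, part 1 answers the elasticity question of [MM2], with no smallness or nondegeneracy assumption on the large soliton. Part 3 removes the restriction $c_2\ll c_1$ from [Mu]. We do not quantify the lost mass, and we do not know whether $E(c_1)$ is always empty.

### Method

As in [MM5], we study the tail of the solution rather than the collision itself. We expand the ingoing solution to all exponential orders and find a term in its left tail that moves slower than every soliton. This term may be oscillatory and hidden behind arbitrarily many larger terms. An extremal argument shows that resonances cannot cancel it. A Paley–Wiener argument then shows that it forces a loss of mass.

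Several tools are borrowed:

- the Darboux transformation for $\partial^3+V\partial$ [LR], used to simplify a linearized operator in the spirit of [CGNT];
- the Evans function [PW];
- monodromy as an obstruction, in the spirit of [Z];
- high-order approximate solutions, as in [DM, CL];
- the Malgrange–Ehrenpreis division argument [Hö, §7.3].

We use the following published facts, for admissible speeds.

- **(F1)** Equation (1.1) is locally well posed in $H^1$. For $f=u^4$, solutions are global and bounded in $H^1$ [KPV; MM1, Remark 3].
- **(F2)** For $N\ge1$, the ingoing $N$-soliton with given parameters exists and is unique [M, Theorem 1 and Remark 2].
- **(F3)** The quadratic form of $L=-\partial^2+c-f'(Q_c)$ is nonnegative on $Q_c^\perp$, and vanishes there only on multiples of $Q_c'$ (Weinstein; see [MM2, Lemma 2.2]).
- **(F4)** The function $\varphi=Q_c'/Q_c$ satisfies $\varphi'<0$. For smooth real $z$ decaying exponentially with its derivatives, $\int\varphi z\,Lz'=-\frac32\int\varphi'(z'-\varphi z)^2$ [MM1, Lemma 3.2].

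## 2. Characteristic roots

In the frame $y=x-ct$, the Airy wave $e^{\mu(x-\mu^2t)}$ equals $e^{\lambda t+\mu y}$, where
$$\lambda=\lambda_c(\mu):=\mu(c-\mu^2).$$
For $\mu=a+ib$, define the *velocity* $\operatorname{vel}\mu=a^2-3b^2$. Then
$$\operatorname{Re}\lambda_c(\mu)=a\,(c-\operatorname{vel}\mu).\tag{2.1}$$

The *roots* of $\lambda$ are the three solutions of $\lambda_c(\mu)=\lambda$. If $\operatorname{Re}\lambda>0$, no root is imaginary. By continuity from large positive $\lambda$ and by (2.1), we can then label the roots so that
$$\operatorname{Re}\mu_1<-\sqrt c,\qquad 0<\operatorname{Re}\mu_2\le\operatorname{Re}\mu_3.$$
Put $\ell_c(\lambda)=\operatorname{Re}\mu_2$.

If $\mu$ is one root, the others are $\frac12(-\mu\pm\sqrt{4c-3\mu^2})$. Write $q_c(\mu)=\operatorname{Re}\sqrt{4c-3\mu^2}\ge0$. Then
$$q_c(\mu)\ge q_{c'}(\mu)\quad\text{for }c>c',\quad\text{strictly unless }q_c(\mu)=0.\tag{2.2}$$
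For $a>0$, squaring shows that
$$q_c(a+ib)\ge3a\iff b^2\ge3a^2-c.\tag{2.3}$$
If $\operatorname{Re}\mu_2=\operatorname{Re}\mu_3$, the relation $\mu_2^2+\mu_2\mu_3+\mu_3^2=c$ gives $\mu_3=\bar\mu_2$, so $\lambda$ is real.

**Lemma 2.1.** *Let $a>0$, and let $\lambda$ be a sum of at least two numbers with positive real parts. Suppose that $\ell_c\ge a$ for every nonreal summand, and for at least one summand. Then $\ell_c(\lambda)>a$.*

*Proof.* Put $B=c-3a^2$. By (2.3), the set $\{\ell_c=a\}$ is the graph $\operatorname{Re}\lambda=\Phi(\operatorname{Im}\lambda)$ of the even positive function given by
$$h=b(B+b^2),\qquad\Phi(h)=a(B+2a^2+3b^2),\qquad b\ge\sqrt{\max(0,-B)}.$$
Considering small and large positive $\lambda$, we see that $\ell_c<a$ to the left of the graph and $\ell_c>a$ to its right.

For $h>0$, the function $\Phi$ increases, and
$$\frac{\Phi(h)}{ah}=\frac{2a^2}h+\frac1b+\frac{2b}{B+b^2}$$
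strictly decreases, since the last two terms together have $b$-derivative $-(B^2+3b^4)/h^2$. Thus $\Phi(h+h')<\Phi(h)+\Phi(h')$ for all real $h,h'$. Finally, adding a positive real number moves a point to the right. ∎

## 3. The linearized equation

Fix an admissible $c$ and consider
$$(Lv)'=\lambda v.\tag{3.1}$$

**Lemma 3.1.** *If $\operatorname{Re}\lambda>0$, then $\lambda-\partial L:H^3\to L^2$ is invertible.*

*Proof.* The operator is a compact perturbation of an invertible constant-coefficient operator. If $v$ is in its kernel, pairing (3.1) with $Q_c$ and with $Lv$ gives $v\perp Q_c$ and $\langle Lv,v\rangle=0$. By (F3), $Lv=0$, so $v=0$. ∎

In the rest of this section we rescale $y$ so that $c=1$, which replaces $f$ by $f/c$. We write $Q$ for the soliton.

### 3.1. A Darboux transformation

Put $W=H(Q)$. This function is even and $O(e^{-3|y|})$.

**Lemma 3.2.** *For $\lambda\ne0$, there is a linear bijection $v\mapsto\tilde v$ from the solutions of (3.1) to those of*
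$$\tilde v'''-\tilde v'+(W\tilde v)'+\lambda\tilde v=0.\tag{3.2}$$
*This map and its inverse are differential operators whose coefficients converge at rate $e^{-|y|}$. For a root $\mu$, the limit of the map at $\pm\infty$ multiplies $e^{\mu y}$ by $\big(\frac{1+\mu}{1-\mu}\big)^{\pm1}$.*

*Proof.* Let $V=f'(Q)$. The equations for $Q$ give
$$W=V+6\varphi',\qquad\varphi''+3\varphi\varphi'+\varphi^3=(1-V)\varphi.$$
Under $z=Lv/\lambda$, $v=z'$, equation (3.1) is equivalent to $z'''+(V-1)z'+\lambda z=0$. The same reduction applies to (3.2), with $W$ in place of $V$.

Define
$$h=-\lambda^{-1}\big(\varphi z''-(\varphi^2+\varphi')z'\big),\qquad\tilde z=z-2h,\qquad k=z+\tilde z.$$
Since $(Q'z''-Q''z')'=-\lambda Q'z$, we have $(Qh)'=Q'z$. Consequently
$$\begin{aligned}
\tilde z'&=z'-\varphi k,\\
\tilde z''&=z''-2\varphi z'+(\varphi^2-\varphi')k,\\
\tilde z'''&=z'''-2\varphi z''+(2\varphi^2-4\varphi')z'+(3\varphi\varphi'-\varphi''-\varphi^3)k.
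\end{aligned}$$
Hence $\tilde z'''+(W-1)\tilde z'=-\lambda z+2\lambda h=-\lambda\tilde z$. Also $\varphi\tilde z''+(\varphi^2-\varphi')\tilde z'=-\lambda h$, which gives the inverse. Set $\tilde v=-\tilde z'$. The multipliers follow from $\varphi(\pm\infty)=\mp1$. ∎

In particular, the transformation preserves exponential bounds at each end.

### 3.2. Jost solutions

Let $g$ solve $g'''-g'+\lambda g=0$ with $g(0)=g'(0)=0$ and $g''(0)=1$. When the roots are simple,
$$g'(y)=\sum_k\frac{\mu_ke^{\mu_ky}}{3\mu_k^2-1}.\tag{3.3}$$
For any ordering $\mu,\mu',\mu''$ of the roots, put $A=\mu-\mu'$ and $B=\mu-\mu''$. Comparing Laplace transforms gives
$$e^{-\mu y}g'(y)=\int_0^ye^{-A(y-s)}\Big(e^{-Bs}+\mu\int_0^se^{-Bs'}ds'\Big)ds.\tag{3.4}$$
If all roots are real, choosing $\mu>0$ shows that $g'\ge0$ on $[0,\infty)$.

Suppose $W=O(e^{-n|y|})$, and let $a_+$ be the largest real part of a root. For a root $\mu$ with $a_+-\operatorname{Re}\mu<n$, Volterra iteration solves
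$$J(y;\mu)=e^{\mu y}-\int_{-\infty}^yg'(y-s)W(s)J(s;\mu)\,ds.\tag{3.5}$$
This is the unique solution of (3.2) equal to $e^{\mu y}(1+O(e^{ny}))$ at $-\infty$. At $+\infty$ it is $O(e^{(a_++\varepsilon)y})$ for every $\varepsilon>0$.

If $\mu'$ is a root of the same $\lambda$ with $a_+-\operatorname{Re}\mu'<n$, set
$$r(\mu,\mu')=\int e^{-\mu'y}W(y)J(y;\mu)\,dy.$$
The iterations and integrals converge locally uniformly in the parameters, so $J$ and $r$ depend holomorphically on them.

By (2.3), a root has strictly the largest real part exactly when it belongs to
$$\Sigma=\{a+ib:\ a>0,\ b^2<3a^2-1\}.$$
Locally uniformly in $\mu\in\Sigma$, the function $e^{-\mu y}J$ is bounded and converges, as $y\to+\infty$, to
$$D(\mu)=1-\frac{r(\mu,\mu)}{\omega(\mu)},\qquad\omega(\mu)=3\mu-\frac1\mu.\tag{3.6}$$

### 3.3. Three properties of the quartic soliton

In this subsection $f(u)=u^4$. Then
$$V=10\operatorname{sech}^2(3y/2),\qquad W=\operatorname{sech}^2(3y/2),\qquad\int W=\tfrac43.$$

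**Lemma 3.3 (oscillatory waves are emitted).** *Let $\lambda>0$ have nonreal roots $\mu_2,\mu_3$. If a nonzero solution of (3.1) decays at $+\infty$, then its expansion at $-\infty$ contains $e^{\mu_2y}$ or $e^{\mu_3y}$.*

*Proof.* In the variable $\zeta=e^{3y}$ we have $V=40\zeta/(1+\zeta)^2$. The equation has exactly three singular points $0,-1,\infty$, all regular. The differences of the roots are nonreal. Hence at each end there is a basis of solutions of the form $e^{\mu_ky}$ times a convergent power series in $\zeta^{\pm1}$.

If the conclusion fails, then $m=e^{-\mu_1y}v$ is holomorphic in a neighborhood of $[0,\infty]$ in the Riemann sphere. The loops about $0$ and $\infty$ generate the fundamental group of the thrice-punctured sphere. Thus $m$ is single-valued and holomorphic away from $-1$, and is meromorphic at $-1$.

Near $y_0=i\pi/3$ we have $V\sim-\frac{40}9(y-y_0)^{-2}$. The indicial equation is
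$$(s-2)\big(s(s-1)-\tfrac{40}9\big)=0,$$
with roots $2$, $\frac83$, $-\frac53$. The order of $m$ at $-1$ is an integer root, so it is $2$. Therefore $m$ is holomorphic on the sphere and has a zero. This forces $m=0$, a contradiction. ∎

**Lemma 3.4 (oscillatory waves are transmitted).** *Let $\operatorname{Re}\lambda>0$ and $\lambda\notin\mathbb R$. No nonzero solution of (3.1) is both $O(e^{\operatorname{Re}\mu_3y})$ at $-\infty$ and $O(e^{\operatorname{Re}\mu_2y})$ at $+\infty$.*

*Proof.* Here $\mu_3\in\Sigma\setminus\mathbb R$. By Lemma 3.2, such a solution would give $D(\mu_3)=0$. We show that every zero of $D$ in $\Sigma$ is real.

Let $\mu=a+ib\in\Sigma$ and $q=q_1(\mu)$. Then $q<3a$ and $q^2\ge3(b^2-a^2)$. In (3.4), take for $\mu''$ a root with smallest real part. Then $\operatorname{Re}A>0$ and
$$4(\operatorname{Re}B)^2=(3a+q)^2\ge9a^2+\tfrac43q^2\ge4|\mu|^2.$$
The bracket in (3.4) therefore has modulus at most $1$, and $|e^{-\mu y}g'(y)|\le y$ for $y\ge0$. It follows that $|e^{-\mu y}J-1|\le Y-1$, where
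$$Y(y)=1+\int_{-\infty}^y(y-s)W(s)Y(s)\,ds.$$

Put $\xi=\frac12(1+\tanh\frac{3y}2)$. Then $W\,dy=\frac43d\xi$ and $(\xi(1-\xi)Y_\xi)_\xi=\frac49Y$. Hence $Y=\sum Y_k\xi^k$, with
$$Y_0=1,\qquad(k+1)^2Y_{k+1}=\big(k(k+1)+\tfrac49\big)Y_k.$$
Thus $kY_k\le\frac49\prod_{i\ge1}\big(1+\frac4{9i(i+1)}\big)\le\frac49e^{4/9}$, and
$$\big|r(\mu,\mu)-\tfrac43\big|\le\frac43\sum_{k\ge1}\frac{Y_k}{k+1}\le\frac{16}{27}e^{4/9}<1.\tag{3.7}$$
At a zero of $D$, the number $\omega(\mu)$ therefore lies in the disc $|\omega-\frac43|<1$.

On the closed disc, the equation $3\mu-1/\mu=\omega$ has exactly one solution $\mu(\omega)$ with positive real part, and $\mu(\omega)$ is holomorphic. We claim that it lies in $\Sigma$. This holds at $\omega=\frac43$. On $\partial\Sigma$ we have
$$|\mu|^2\omega=4ab^2+ib(6a^2+2b^2),$$
so $|\operatorname{Im}\omega|\ge\sqrt3\operatorname{Re}\omega$. No point of the closed disc satisfies this inequality, and the claim follows by connectedness.

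By (3.7) and Rouché's theorem, $\omega-r(\mu(\omega),\mu(\omega))$ has exactly one zero in the disc. By conjugation symmetry, this zero is real. ∎

Now let the roots of $\lambda>0$ be real and distinct, so that $0<\mu_2<1/\sqrt3<\mu_3<1$. A solution of (3.1) or (3.2) that is bounded at $-\infty$ satisfies, for some $\varepsilon>0$,
$$v=\begin{cases}\alpha_2e^{\mu_2y}+\alpha_3e^{\mu_3y}+O(e^y),&y\to-\infty,\\ \beta_2e^{\mu_2y}+\beta_3e^{\mu_3y}+O(e^{-\varepsilon y}),&y\to+\infty.\end{cases}$$

**Lemma 3.5 (slow real waves have a sign).** *If $\frac{\sqrt3}2\le\mu_3<1$, then $\alpha_2=T\beta_2-T'\beta_3$, where $T,T'>0$ are independent of $v$.*

*Proof.* The multipliers in Lemma 3.2 are positive, so it suffices to treat (3.2). By (3.3) and (3.5), we have $\beta=S\alpha$, where
$$S_{ki}=\delta_{ki}-\frac{\mu_k\,r(\mu_i,\mu_k)}{3\mu_k^2-1},\qquad i,k\in\{2,3\}.$$
This matrix is continuous up to $(\mu_2,\mu_3)=(0,1)$.

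The terms $k=1,2$ in (3.3) are nonpositive. Hence $0\le e^{-\mu_3y}g'(y)\le1/\omega$ for $y\ge0$, where
$$\omega=\omega(\mu_3)\ge\frac5{2\sqrt3}>\frac43.$$
A continuity argument in (3.5) gives $0<1-\frac4{3\omega}\le e^{-\mu_3y}J(y;\mu_3)\le1$. Therefore $S_{33}>0$, and $S_{23}>0$ when $\mu_3<1$.

By Lemmas 3.1 and 3.2, $\det S\ne0$ for $\mu_3<1$. At $\mu_3=1$ we have $\det S=S_{33}>0$. So $\det S>0$ throughout, and $\alpha_2=(S_{33}\beta_2-S_{23}\beta_3)/\det S$. ∎

## 4. Expansion to all orders

We return to general $f$. Let $u$ be an ingoing $N$-soliton with $N\ge2$. Write
$$\kappa_j=\sqrt{c_j},\qquad y_j=x-c_jt,\qquad R_j=Q_{c_j}(y_j-x_j),\qquad R=\sum R_j.$$
For $t\ll0$, soliton $1$ is the leftmost.

An *exponential polynomial* is a finite sum of polynomials times exponentials of complex linear forms. A *profile* is a smooth function of $y$ with the following property: at each end and for every $A$, it equals an exponential polynomial up to $O(e^{-A|y|})$, together with all derivatives. Its *leading exponents* are those with largest real part at $+\infty$, and those with smallest real part at $-\infty$.

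Iterating variation of constants gives the following facts.

- The soliton $Q_c$ is a profile, with leading term a positive multiple of $e^{-\sqrt c|y|}$. Smooth functions of $Q_c$ are profiles.
- If $(\lambda-\partial L)v$ is a profile, then so is $v$. Each leading exponent of $v$ is a root of $\lambda$ or an exponent of $(\lambda-\partial L)v$.

**Proposition 4.1.** *As $t\to-\infty$ with $y_j$ bounded, there is an asymptotic expansion, differentiable term by term,*
$$u\sim R_j+\sum_{\lambda\in\Lambda_j}e^{\lambda t}v_{j,\lambda}(t,y_j).\tag{4.1}$$
*Here $\Lambda_j\subset\{\operatorname{Re}\lambda>0\}$ is finite in each half-plane $\operatorname{Re}\lambda<K$. Each $v_{j,\lambda}$ is a nonzero polynomial in $t$ whose coefficients are profiles.*

*There are formal series $G_0,\dots,G_N$, with terms $P(t,x)e^{\rho x+bt}$ and $P$ polynomial, such that expanding the profiles in (4.1) gives $G_{j-1}$ at $-\infty$ and $G_j$ at $+\infty$.*

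*All terms of $G_0$ have $\operatorname{Re}\rho>0$, and all terms of $G_N$ have $\operatorname{Re}\rho<0$. On a strip $x=Ct+O(1)$, $t\to-\infty$, the expansion of $u$ is $G_0$ if $C>c_1$, and $G_N$ if $C<c_N$.*

*Proof.* Put
$$m_j=\tfrac12(c_j+c_{j+1}),\qquad d_j=\tfrac12(c_j-c_{j+1}),\qquad\delta=\kappa_N\min_jd_j.$$
Cover the line by the intervals $I_j=[m_{j-1}t-1,m_jt+1]$, where $I_1$ is unbounded on the left and $I_N$ on the right. Call $I_j\cap I_{j+1}$ the $j$th *overlap*. Write $h=O_\theta$ on a region if every space-time derivative of $h$ has $L^2_x$ norm $O(e^{\theta't})$ there, for all $\theta'<\theta$.

**Step 1: a class of expandable functions.** Let $\mathcal E$ consist of the functions $h=O_0$ such that, for every $j$ and $K$,
$$h=\text{a finite sum of terms }t^ke^{\lambda t}\psi(y_j)\ +\ O_K\quad\text{on }I_j.$$
Here the $\psi$ are profiles, required to decay exponentially at $-\infty$ if $j=1$ and at $+\infty$ if $j=N$.

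Taking $y_j$ bounded shows that the terms with $\operatorname{Re}\lambda<K$ are uniquely determined. Call them the *inner terms*.

On the $j$th overlap, the approximations from $I_j$ and $I_{j+1}$ both reduce, modulo $O_K$, to exponential polynomials in $(t,x)$. Their terms with $\operatorname{Re}(b+m_j\rho)<K$ must agree. Fixing $(\rho,b)$ and taking $K$ large, we see that the inner terms at $j$ and at $j+1$ produce the same series $G_j(h)$. This series is the expansion of $h$ on the overlap.

The assertions about $G_0$ and $G_N$ follow likewise from the decay conditions on the profiles. It therefore suffices to prove that $u\in\mathcal E$ and $u-R=O_\delta$.

The class $\mathcal E$ is closed under sums, products and derivatives. It contains $t^ke^{\lambda t}\psi(y_j)$ whenever $\operatorname{Re}\lambda\ge0$ and $\psi$ is an exponentially decaying profile: on the other intervals, use the expansion of $\psi$. If $U\in\mathcal E$ is real and $U-R=O_\delta$, then Taylor expansion about $R_j$ on $I_j$ shows that $f(U),f'(U)\in\mathcal E$.

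**Step 2: an approximate inverse.** Put $\mathcal A=\partial_t+\partial_x^3$ and
$$\mathcal L=\mathcal A+\partial_x(f'(R)\,\cdot),\qquad\mathcal L_j=\mathcal A+\partial_x(f'(R_j)\,\cdot).$$
Let $e\in\mathcal E$ be $O_\theta$, with $\theta>0$. We construct $w\in\mathcal E$ such that
$$w=O_\theta,\qquad e+\mathcal Lw=O_{\theta+\delta}.\tag{4.2}$$

We first correct the overlaps. For $1\le j<N$, let $h_j$ be the finite sum of the terms of $G_j(e)$ with $\operatorname{Re}(b+m_j\rho)<\theta+\delta$. By Step 1, these terms satisfy $\operatorname{Re}(b+c\rho)\ge\theta$ at $c=c_j$ and $c=c_{j+1}$, hence for all $c$ in between. Solve $\mathcal A\tilde h_j=-h_j$ by an exponential polynomial with the same exponents.

Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The correction $\sum_j\chi(y_j)\chi(-y_{j+1})\tilde h_j$ belongs to $\mathcal E$ and is $O_\theta$. Since $f'(R)=O_\delta$ on the overlaps, it makes the error $O_{\theta+\delta}$ there.

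We next correct the intervals, in the order $j=N,N-1,\dots,1$. Suppose that the current error $e$ is $O_\theta$ everywhere, and is $O_{\theta+\delta}$ on the overlaps and on $I_k$ for $k>j$. Let $e_j$ be the sum of its inner terms at $j$ with $\operatorname{Re}\lambda<\theta+\delta$.

The bounds on the overlaps imply that every exponent $\rho$ of a profile in the approximation of order $\theta+\delta$ on $I_j$ satisfies
$$\begin{aligned}\operatorname{Re}(\lambda-d_j\rho)&\ge\theta+\delta&&\text{at }+\infty\quad(j<N),\\ \operatorname{Re}(\lambda+d_{j-1}\rho)&\ge\theta+\delta&&\text{at }-\infty\quad(j>1).\end{aligned}\tag{4.3}$$
Thus $e-e_j=O_{\theta+\delta}$ on $I_j$. Moreover, the profiles of $e_j$ decay exponentially, and $e_j=O_{\theta+\delta}$ on every other interval.

Solve $\mathcal L_jw_j=-e_j$ with decaying profiles, using Lemma 3.1 and descending induction on the power of $t$. Then $w_j\in\mathcal E$ and $w_j=O_\theta$. For $j<N$, the first line of (4.3) also holds for $w_j$, because $-d_j\operatorname{Re}\mu_1>d_j\kappa_j\ge\delta$. So $w_j=O_{\theta+\delta}$ on $I_k$ for $k>j$.

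On $I_j$ and on all overlaps, $f'(R)-f'(R_j)=O_\delta$. The new error
$$e-e_j+(\mathcal L-\mathcal L_j)w_j$$
therefore satisfies the induction hypothesis with $j-1$ in place of $j$. This proves (4.2).

**Step 3: the exact solution.** The residual $\mathcal AR+\partial_xf(R)$ is $O_\delta$. Iterating (4.2) and taking real parts, we obtain $U_k\in\mathcal E$ with
$$U_1=R,\qquad U_{k+1}-U_k=O_{k\delta},\qquad\mathcal AU_k+\partial_xf(U_k)=O_{k\delta}.$$

Fix an integer $s\ge2$. Solve (1.1) forward from the data $U_k(t_n)$, where $t_n\to-\infty$. As long as the difference $z$ from $U_k$ satisfies $\|z\|_{H^s}\le1$, the standard energy estimate gives, for sufficiently negative $t$,
$$\tfrac d{dt}\|z\|_{H^s}\le C_s\|z\|_{H^s}+C_{s,k}e^{(k-1)\delta t}.$$
The constant $C_s$ is independent of $k$, because $\|U_k-R\|_{H^{s+1}}\le1$ for such $t$.

If $(k-1)\delta>C_s$, Gronwall's inequality gives $\|z\|_{H^s}\lesssim e^{(k-1)\delta t}$ on $[t_n,T]$, with $T$ and the constant independent of $n$. A limit of these solutions is an ingoing $N$-soliton, which equals $u$ by (F2). Since $s$ and $k$ can be arbitrarily large, and the equation controls time derivatives, we get $u-U_k=O_{k\delta}$ for every $k$. Hence $u\in\mathcal E$ and $u-R=O_\delta$. ∎

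### Modes

Let $M_j$ be the set of $\mu$ such that $e^{\mu(x-\mu^2t)}$ occurs in $G_j$, with a nonzero polynomial coefficient. We call these $\mu$ *modes*. Abbreviate $\lambda_j=\lambda_{c_j}$ and $\ell_j=\ell_{c_j}$.

The *tails* of soliton $j$ are the modes $\kappa_j\in M_{j-1}$ and $-\kappa_j\in M_j$. Their coefficients are positive constants. Every other $\mu\in M_{j-1}\cup M_j$ satisfies $\lambda_j(\mu)\in\Lambda_j$.

For $\lambda\in\Lambda_j$, call the root $\mu_1$ *incoming* if it belongs to $M_{j-1}$. Call $\mu_2$ or $\mu_3$ *incoming* if it belongs to $M_j$. Call $\lambda$ *primitive* if it is not a sum of two or more elements of $\Lambda_j$. The following three rules hold.

**(R1)** *A primitive $\lambda$ has an incoming mode.* Nonlinear terms do not contribute at a primitive exponent, so $e^{\lambda t}v_{j,\lambda}$ solves the linearized equation. The top coefficient of $v_{j,\lambda}$ as a polynomial in $t$ then solves (3.1), up to translation. By Lemma 3.1, one of its leading exponents is incoming. This also shows that $v_{j,\lambda}$ is independent of $t$ if all incoming modes have constant coefficients.

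**(R2)** *An incoming mode $\mu$ is either a tail of the adjacent soliton $k=j\pm1$, or has a parent $\lambda'=\lambda_k(\mu)\in\Lambda_k$ with $\operatorname{Re}\lambda'<\operatorname{Re}\lambda$.* Indeed, $\lambda-\lambda'=(c_j-c_k)\mu$, and no mode of $M_0$ or $M_N$ is incoming.

**(R3)** *The smallest real part in $\Lambda_N$ is $\lambda_*=\kappa_{N-1}(c_{N-1}-c_N)$, and $\lambda_*\in\Lambda_N$.* An incoming mode at soliton $N$ has $\operatorname{Re}\mu<0$ and $\operatorname{Re}\lambda_{N-1}(\mu)\ge0$. By (2.1), $\operatorname{vel}\mu\ge c_{N-1}$, so $|\operatorname{Re}\mu|\ge\kappa_{N-1}$ and $\operatorname{Re}\lambda_N(\mu)\ge\lambda_*$. The tail $-\kappa_{N-1}$ gives equality.

## 5. A slow mode reaches the left tail

**Proposition 5.1.** *If $f(u)=u^4$, then $M_0$ contains a mode of velocity less than $c_N/3$. If $c_N<\frac34c_{N-1}$, it contains a mode of velocity $3c_N-2c_{N-1}$.*

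We first record a monotonicity property.

**Lemma 5.2.** *Let $0<a\le\kappa_{N-1}/2$. Suppose that an incoming mode $\mu$ of $\lambda\in\Lambda_j$ has a parent $\lambda'\in\Lambda_k$ with $\ell_k(\lambda')\ge a$. Then $\ell_j(\lambda)\ge a$. Equality is possible only if $\mu=\mu_2$ and $\operatorname{Re}\mu_2<\operatorname{Re}\mu_3$.*

*Proof.* Suppose $k=j-1$. At both solitons, $\ell=\frac12(|\operatorname{Re}\mu|-q_c(\mu))$. By (2.2), $\ell_j(\lambda)>\ell_k(\lambda')$ unless $q_{c_k}(\mu)=0$. In that case $\mu$ is real and $\ell_j(\lambda)=|\mu|/2\ge\kappa_k/\sqrt3>a$.

Suppose $k=j+1$. At both solitons, the two positive real parts of roots are $\operatorname{Re}\mu$ and $\frac12(q_c(\mu)-\operatorname{Re}\mu)$. Both are at least $a$ at $c=c_k$. By (2.2), the second is strictly larger at $c=c_j$. ∎

*Proof of Proposition 5.1.*

**Case I: $c_N<\frac34c_{N-1}$.** Put $a=\kappa_{N-1}/2$. At soliton $N$, the roots of $\lambda_*$ are
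$$-\kappa_{N-1},\qquad a\pm\tfrac i2\sqrt{3c_{N-1}-4c_N}.$$
By (R3), $\lambda_*$ is primitive. By (R1) and Lemma 3.3, one of the two nonreal roots belongs to $M_{N-1}$. Call it $\mu_*$. Its velocity is $3c_N-2c_{N-1}<c_N/3$.

*Claim. If $\lambda\in\Lambda_j$ has a nonreal root, then $\ell_j(\lambda)\ge a$. If $\lambda$ is nonreal and $\ell_j(\lambda)=a$, then $\lambda$ is primitive and its only incoming mode is $\mu_2$.*

Suppose first that $\lambda$ is real. Then $\mu_3=\bar\mu_2$, so $\ell_j(\lambda)=|\mu_1|/2$. We have $|\mu_1|\ge\kappa_{N-1}$: for $j<N$ because $|\mu_1|>\kappa_j$, and for $j=N$ because $\lambda\ge\lambda_*$.

For nonreal $\lambda$, use induction on $\operatorname{Re}\lambda$, simultaneously for all $j$. If $\lambda$ is not primitive, Lemma 2.1 gives $\ell_j(\lambda)>a$. If $\lambda$ is primitive, it has an incoming mode. Each incoming mode is nonreal, so by (R2) it has a parent, to which the induction hypothesis applies. Lemma 5.2 proves the claim.

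Now suppose that $\mu_*\in M_j$, where $1\le j<N$. Then
$$\lambda=\lambda_j(\mu_*)=\lambda_*+(c_j-c_N)\mu_*$$
is a nonreal element of $\Lambda_j$, and $\ell_j(\lambda)\le\operatorname{Re}\mu_*=a$. By the claim, $\lambda$ is primitive, $\mu_2=\mu_*$, $\mu_1\notin M_{j-1}$, and $\mu_3\notin M_j$.

If $\mu_*\notin M_{j-1}$, the top coefficient of $v_{j,\lambda}$ contradicts Lemma 3.4. So $\mu_*\in M_{j-1}$. By descending induction, $\mu_*\in M_0$.

**Case II: $c_N\ge\frac34c_{N-1}$.** Define
$$\gamma(\kappa)=\tfrac12\big(\sqrt{4-3\kappa^2}-\kappa\big).\tag{5.1}$$
This is a decreasing involution of $[0,1]$, and it exchanges the two positive roots when $c=1$. Put
$$\gamma_j=\kappa_j\,\gamma(\kappa_{j+1}/\kappa_j),\qquad a=\min_{j<N}\gamma_j.$$
Then $0<a\le\gamma(\frac{\sqrt3}2)\kappa_{N-1}<\kappa_{N-1}/4$. In particular, $a^2<c_N/3$. We show that $a\in M_0$.

*Claim. Every $\lambda\in\Lambda_j$ satisfies $\ell_j(\lambda)\ge a$. In case of equality, $\lambda$ is primitive, and its only possible incoming modes are $\mu_2$ and the tail $\kappa_{j+1}$.*

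Use induction on $\operatorname{Re}\lambda$ again. Lemma 2.1 treats nonprimitive $\lambda$, and Lemma 5.2 treats incoming modes that have a parent. It remains to consider tails.

If the tail $\kappa_{j+1}$ is incoming, the positive roots are $\kappa_{j+1}>a$ and $\gamma_j\ge a$. So $\ell_j(\lambda)\ge a$, which is equivalent to $\lambda_j(\kappa_{j+1})\ge\lambda_j(a)$.

If the tail $-\kappa_{j-1}$ is incoming, then
$$\lambda=\kappa_{j-1}(c_{j-1}-c_j)>\lambda_{j-1}(\kappa_j)\ge\lambda_{j-1}(a)>\lambda_j(a),$$
so $\ell_j(\lambda)>a$. This proves the claim.

Let $P_j$ be the coefficient of $e^{a(x-a^2t)}$ in $G_j$. Note that $\ell_j(\lambda_j(a))=a$ for all $j$. By the claim and (R1), $\lambda_N(a)\notin\Lambda_N$, so $P_{N-1}=0$.

Let $j<N$ and suppose that $P_j$ is constant. Consider $v_{j,\lambda}$ at $\lambda=\lambda_j(a)$, taken to be zero if $\lambda\notin\Lambda_j$. By the claim and (R1), it is independent of $t$, solves (3.1), and decays at $-\infty$. At $+\infty$, the coefficient of $e^{\mu_2y}$ is $P_j$. The coefficient $B_j$ of $e^{\mu_3y}$ is positive if $\gamma_j=a$, and zero otherwise.

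Since $\mu_3/\kappa_j=\gamma(a/\kappa_j)\ge\sqrt3/2$, Lemma 3.5 applies. Translation by $x_j$ only multiplies coefficients by positive numbers. Hence $P_{j-1}$ is constant, and
$$P_{j-1}=T_jP_j-T_j'B_j,\qquad T_j,T_j'>0.$$
All $B_j$ are nonnegative and at least one is positive. Therefore $P_0<0$. ∎

## 6. A slow mode forces a loss of mass

Here $f$ is again general.

**Proposition 6.1.** *Let $u$ be an ingoing $N$-soliton, global and bounded in $H^1$. Suppose that $\int_{x<\sigma_0t}u^2\to0$ as $t\to+\infty$, for some $0<\sigma_0\le c_1$. Then:*

1. *Every $\mu\in M_0$ has $\operatorname{vel}\mu\ge\sigma_0$.*
2. *If $u$ has an expansion to all orders in exponential polynomials on $|x|\le1$ as $t\to+\infty$, then every term of $G_0$ occurs in it with the same coefficient.*

*Proof.* **Step 1: exponential decay.** We use Kato's monotonicity formula, as in [MM1, MM5]. Put $m(t)=\min(c_1t,\sigma_0t)$. By the hypotheses and continuity in $H^1$, the solution is uniformly small on $x\le m(t)-A_0$ when $A_0$ is large. Choose $A_0$ so that $|2uf(u)-2F(u)|\le\sigma_0u^2/4$ there.

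Let $\psi(x)=(1+e^{\varepsilon x})^{-1}$, with $\varepsilon^2=\sigma_0/4$. Given $t_0$ and $A>0$, evaluate $\psi$ at $x-m(t_0)+A-\frac{\sigma_0}2(t-t_0)$. For $t\ge t_0$,
$$\begin{aligned}\frac d{dt}\int u^2\psi&=\int|\psi'|\Big(3u_x^2+\frac{\sigma_0}2u^2-2uf(u)+2F(u)\Big)+\int u^2\psi'''\\&\ge-K e^{-\varepsilon(A+\sigma_0(t-t_0)/2)}.\end{aligned}$$
Since $\int u^2\psi\to0$ as $t\to+\infty$, we get $\int_{x<m(t_0)-A}u^2(t_0)\lesssim e^{-\varepsilon A}$. The $H^1$ bound then gives pointwise exponential decay in $m(t)-x$.

Fix $0<\sigma<\sigma_0$ and $C>\max(c_1,3\sigma)$. Put
$$\xi=\sigma t-x,\qquad\eta=Ct-x,\qquad\Omega=\{\xi>0,\ \eta>0\}.$$
For all sufficiently small $\delta>0$,
$$|u|\lesssim e^{-\delta(\xi+\eta)}\quad\text{on }\Omega.\tag{6.1}$$

Write the terms of $G_0$ as polynomials times $e^{-\alpha\xi-\beta\eta}$. By Proposition 4.1, $G_0$ is the expansion of $u$ as $\xi\to\infty$ with $\eta$ bounded. Let $U_\theta$ be the finite sum of its terms with $\operatorname{Re}\alpha<\theta$. Define
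$$\mathcal H_\theta=\{h:\ e^{\theta'\xi+\delta'\eta}h\in L^2(\Omega)\text{ for all }\theta'<\theta,\ \delta'<\delta\}.$$
We prove the following for $\theta=\delta,2\delta,\dots$:
$$\text{every term of }U_\theta\text{ has }\operatorname{Re}\beta\ge\delta,\quad\text{and}\quad u-U_\theta\in\mathcal H_\theta.\tag{6.2}$$
By (6.1), this holds for $\theta=\delta$, with $U_\delta=0$. Assume that it holds for $\theta$.

**Step 2: the Laplace transform.** Say that a function *expands* if, modulo $\mathcal H_{\theta+\delta}$, it is a finite sum of terms $\xi^ke^{-\alpha\xi}\phi(\eta)$, with $e^{\delta'\eta}\phi\in L^2(0,\infty)$ for all $\delta'<\delta$.

We have $|f(u)-f(U_\theta)|\lesssim(|u|+|U_\theta|)|u-U_\theta|$. By Taylor's formula, $f(u)$ is therefore an exponential polynomial modulo $\mathcal H_{\theta+\delta}$, and it expands.

Set $X=\chi(\xi)\chi(\eta)$ and $h=Xu$. Then $\mathcal Ah=h_0+\partial_xh_1+\partial_x^2h_2$, where
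$$h_0=(X_t+X_{xxx})u+X_xf(u),\qquad h_1=-3X_{xx}u-Xf(u),\qquad h_2=3X_xu.$$
Each $h_i$ expands. Indeed, on the support of a derivative of $X$, either $\xi\le1$ and (6.1) applies, or $\eta\le1$ and Proposition 4.1 applies.

Define $\hat h(s,\tau)=\iint e^{s\xi+\tau\eta}h\,d\xi\,d\eta$. Put $\mu=s+\tau$ and $\mathcal T_\theta=\{\operatorname{Re}s<\theta,\ \operatorname{Re}\tau<\delta\}$. On $\mathcal T_\delta$,
$$\Pi\hat h=\hat h_0+\mu\hat h_1+\mu^2\hat h_2,\qquad\Pi=(s+\tau)^3-\sigma s-C\tau.$$
The right side extends meromorphically to $\mathcal T_{\theta+\delta}$, with poles only on finitely many lines $s=\alpha$. Choose a product $\varrho(s)$ of factors $(s-\alpha)/(s-\theta-2\delta)$ that removes the poles of each $\hat h_i$. Then
$$\mathcal G=\varrho\,(\hat h_0+\mu\hat h_1+\mu^2\hat h_2)$$
is holomorphic on $\mathcal T_{\theta+\delta}$. The $L^2$ norms of $\mathcal G/(1+|\mu|^2)$ on the planes $\operatorname{Re}(s,\tau)=\text{const}$ are locally bounded.

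**Step 3: division by $\Pi$.** The curve $\Pi=0$ is parametrized by $\mu=a+ib\in\mathbb C$:
$$s=\frac{\mu(C-\mu^2)}{C-\sigma},\qquad\tau=\frac{\mu(\mu^2-\sigma)}{C-\sigma}.$$
On this curve,
$$\operatorname{Re}s=\frac{a(C-\operatorname{vel}\mu)}{C-\sigma},\qquad\operatorname{Re}\tau=\frac{a(\operatorname{vel}\mu-\sigma)}{C-\sigma}.$$
We may assume that $\delta$ was chosen smaller than the positive number $\tau(\sqrt{C/3})$.

Every point of the curve in $\mathcal T_{\theta+\delta}$ can be joined to $\mathcal T_\delta$ along the curve, without leaving $\mathcal T_{\theta+\delta}$. To see this, we may assume $\operatorname{Re}s>0$.

- If $a<0$, increase $|b|$ until $\operatorname{vel}\mu=C$. Then $\operatorname{Re}s$ decreases to $0$, and $\operatorname{Re}\tau$ stays negative.
- If $a>0$, decrease $a$ with $\operatorname{vel}\mu$ fixed, until $a=0$ or $b=0$. Both real parts shrink proportionally. If $b=0$ is reached, then $a^2<C/3$ by the choice of $\delta$. Continue along the real axis to $0$. Along this segment $s$ decreases, and $\tau<\delta$ by convexity.

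Since $\mathcal G$ vanishes on the curve in $\mathcal T_\delta$, it vanishes on the curve in $\mathcal T_{\theta+\delta}$ by analytic continuation. Since $\partial_s\Pi-\partial_\tau\Pi=C-\sigma\neq0$, the quotient $\mathcal F=\mathcal G/\Pi$ is holomorphic on $\mathcal T_{\theta+\delta}$. It extends $\varrho\hat h$.

For small $\epsilon>0$ we have
$$(1+|3\mu^2-\sigma|)\,|\mathcal F(s,\tau)|\le C_\epsilon\int_{|\zeta|<\epsilon}|\mathcal G(s+\zeta,\tau)|\,d^2\zeta.\tag{6.3}$$
Indeed, let $\zeta_i$ be the zeros of the monic cubic $\Pi(s+\zeta,\tau)$. The radii in $(\epsilon/2,\epsilon)$ at distance at least $\epsilon/24$ from all $|\zeta_i|$ form a set of measure at least $\epsilon/4$. On the corresponding circles, $|\Pi|\gtrsim_\epsilon\prod(1+|\zeta_i|)\ge1+|3\mu^2-\sigma|$. The mean value property gives (6.3).

Thus $\mathcal F$ has locally bounded $L^2$ norms on the planes $\operatorname{Re}(s,\tau)=\text{const}$. Subtract from $\hat h=\mathcal F/\varrho$ its principal parts in $s$. By Cauchy's formula, their coefficients are holomorphic in $\operatorname{Re}\tau<\delta$, with locally bounded $L^2$ norms on vertical lines. The Paley–Wiener theorem now shows that $h$ expands.

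**Step 4: identifying the terms.** On $\xi,\eta>1$ we have $h=u$. Insert the expansion into $\mathcal Au=-\partial_xf(u)$, and test against $\xi$-translates of a test function. For each $\alpha$ with $\operatorname{Re}\alpha<\theta+\delta$, the coefficients $\phi(\eta)$ solve a triangular system of constant-coefficient ODEs whose sources are exponential polynomials. They are therefore exponential polynomials on $\eta>1$.

They agree with the coefficients of $G_0$ on $1<\eta<2$, hence on all of $\eta>1$. Their weighted integrability gives $\operatorname{Re}\beta\ge\delta$. Together with the known expansion on $0<\eta<1$, this proves (6.2) for $\theta+\delta$.

For a mode $\mu\in M_0$, we have $(C-\sigma)\operatorname{Re}\beta=\operatorname{Re}\mu\,(\operatorname{vel}\mu-\sigma)$. Thus $\operatorname{vel}\mu>\sigma$. Letting $\sigma\uparrow\sigma_0$ proves assertion 1.

On $|x|\le1$, $t\gg1$, statement (6.2) gives $e^{\theta'\sigma t}(u-U_\theta)\in L^2$ for all $\theta'<\theta$. Taking $\theta$ large and using uniqueness of exponential expansions proves assertion 2. ∎

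**Proof of Theorem 1.** If (1.2) fails for $\sigma=c_N/3$, Propositions 5.1 and 6.1 contradict each other. If $c_{N-1}\ge\frac32c_N$, the mode in Proposition 5.1 has nonpositive velocity, so (1.2) holds for every $\sigma>0$.

Suppose that $u$ is also outgoing, with smallest speed $c^+$. There are at least two outgoing solitons, since otherwise (F2) would make $u$ a single soliton. By (1.2), $c^+\le c_N/3$. Applying (1.2) to $u(-t,-x)$ gives $c_N\le c^+/3$, a contradiction. ∎

## 7. General nonlinearities

Rescale so that $c_1=1$ and $c_2=\kappa^2$. Let $W$, $J$ and $r$ be associated with the large soliton, and let $\gamma=\gamma(\kappa)$ be given by (5.1). The hypothesis of Theorem 2 says that $W\not\equiv0$.

**Lemma 7.1.** *If the collision is elastic, then $r(\kappa,\gamma(\kappa))=0$.*

*Proof.* By (R3), $\operatorname{Re}\lambda\ge1-\kappa^2$ on $\Lambda_2$. By (R1) and (R2), the number $\lambda_0=\kappa(1-\kappa^2)$ has the smallest real part in $\Lambda_1$, and its only incoming mode is the tail $\kappa$. Thus $v=v_{1,\lambda_0}$ is a nonzero solution of (3.1), independent of $t$. It decays at $-\infty$, and equals $\beta e^{\kappa y}+o(1)$ at $+\infty$.

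Rule (R3) also shows that a real mode $-\mu\in M_2$ is either the tail $-\kappa$, with constant coefficient, or satisfies $\mu\ge1$. Apply this to the ingoing 2-soliton $u(-t,-x)$. By Proposition 6.1(2), the only possible mode of $M_0$ in $(0,1)$ is $\kappa$, with constant coefficient. Therefore $v=\alpha e^{\kappa y}+O(e^y)$ at $-\infty$.

By Lemma 3.2, $\tilde v$ has asymptotics of the same form at both ends. So it is a nonzero multiple of $J(\cdot;\kappa)$. By (3.5), the coefficient of $e^{\gamma y}$ in $J$ at $+\infty$ is a nonzero multiple of $r(\kappa,\gamma)$. When $\gamma=\kappa$, the same is true of the coefficient of $ye^{\kappa y}$ instead. In either case this coefficient vanishes. ∎

**Lemma 7.2.** *If $r(\kappa,\gamma(\kappa))=0$ for infinitely many $\kappa\in(0,1)$, then $W\equiv0$.*

*Proof.* Either $W\sim we^{-n|y|}$ with $w\neq0$ and an integer $n\ge3$, or $W$ decays faster than every exponential. In the second case put $n=\infty$.

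Parametrize all ordered triples of roots by
$$\mu^{(k)}(\vartheta)=\tfrac2{\sqrt3}\cos\big(\vartheta+\tfrac{2\pi k}3\big),\qquad k=0,1,2,\quad\vartheta\in\mathbb C.$$
The diameter of the set of their real parts equals $\cosh(\operatorname{Im}\vartheta)$ times a function of $\operatorname{Re}\vartheta$ bounded by $2$. The region where this diameter is less than $n$ is therefore connected and contains the real axis.

The function $r(\mu^{(0)},\mu^{(1)})$ is holomorphic in this region and has infinitely many zeros in a compact real interval. Hence it vanishes identically there.

*Case $n<\infty$.* Take $\mu=a+ib$ with $a^2-3b^2=1$ and $b>0$, and let $a\uparrow n/2$. Then $\mu\in\Sigma$, and the other roots are $-\bar\mu$ and $-2ib$. The limit $\mu_0$ also lies in $\Sigma$, and the corresponding $\lambda$ is imaginary and nonzero. By (3.6),
$$0=(n-2a)\,r(\mu,-\bar\mu)=(n-2a)\int e^{2ay}W\,e^{-\mu y}J\,dy\longrightarrow wD(\mu_0).$$
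So $D(\mu_0)=0$. By continuity, $r(\mu,-2ib)$ also vanishes in the limit.

Formulas (3.3) and (3.5) now show that $J(\cdot;\mu_0)$ decays exponentially at both ends. Lemma 3.2 gives a nonzero exponentially decaying $z$ with $Lz'=\lambda z$. By (F4),
$$0=\operatorname{Re}\lambda\int\varphi|z|^2=-\frac32\int\varphi'\,|z'-\varphi z|^2.$$
Thus $z$ is a multiple of $Q$, and $\lambda z=Lz'=0$. This contradiction excludes the case $n<\infty$.

*Case $n=\infty$.* Now $J$ is entire in $\mu$. Put
$$Z(y;\mu)=e^{\mu y}-\mu\int_{-\infty}^yg(y-s)W(s)J(s;\mu)\,ds.$$
Then $Z'=\mu J$ and $Z'''+(W-1)Z'+\lambda Z=0$.

For large $\mu\in\overline\Sigma$, the roots have mutual distances comparable to $|\mu|$. So $e^{-\mu y}g'=O(|\mu|^{-1})$ and $e^{-\mu y}g=O(|\mu|^{-2})$ for $y\ge0$. Uniformly in $y$, this gives
$$e^{-\mu y}J=1+O(1/\mu),\qquad e^{-\mu y}Z=1+O(1/\mu).\tag{7.1}$$
The expression $D(\mu)$ in (3.6) is also $1+O(1/\mu)$.

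Since $r$ vanishes on pairs of distinct roots, $Z-D(\mu)e^{\mu y}$ decays faster than every exponential at $+\infty$. As $W$ is even, it follows that $Z(-y;\mu)=D(\mu)Z(y;-\mu)$. Thus (7.1) also holds on $-\overline\Sigma$.

For any other large $\mu$, the remaining roots satisfy $\mu'\in\overline\Sigma$ and $\mu''\in-\overline\Sigma$. Put $Z_1=Z(\cdot;-\mu')$, $Z_2=Z(\cdot;-\mu'')$ and $Y=Z_1Z_2'-Z_1'Z_2$. Then
$$Y''+(W-1)Y=Z_1'Z_2''-Z_1''Z_2',$$
and the derivative of the right side is $-\lambda Y$. So $Y$ solves (3.2). Its behavior at $-\infty$ gives $Y=(\mu'-\mu'')J(\cdot;\mu)$.

The first estimate in (7.1) therefore holds for all large $\mu$. By Liouville's theorem, $J=e^{\mu y}$. Equation (3.2) then gives $(We^{\mu y})'=0$ for all $\mu$, so $W\equiv0$. ∎

**Proof of Theorem 2.** Part 1 follows from Lemmas 7.1 and 7.2.

For part 2, we have $W\le0$ and $g'\ge0$, so iterating (3.5) gives $J(y;\kappa)\ge e^{\kappa y}$. Hence $r(\kappa,\gamma)<0$ for every $\kappa\in(0,1)$, and Lemma 7.1 applies.

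For part 3, take the least $q\ge4$ with $f^{(q)}(0)\ne0$. For small $c_1$, we have $Q_{c_1}(y/\sqrt{c_1})\asymp c_1^{1/(p-1)}e^{-|y|}$ [MM2, Remark 1]. The rescaled potential $W=c_1^{-1}H(Q_{c_1}(y/\sqrt{c_1}))$ therefore has constant sign, and
$$|W|\asymp\epsilon e^{-(q-1)|y|},\qquad\epsilon=c_1^{(q-p)/(p-1)}.$$
Iterating (3.5) gives, uniformly for $\kappa\in[0,1]$,
$$r(\kappa,\gamma)=\int e^{(\kappa-\gamma)y}W\,dy+O(\epsilon^2).$$
The integral has modulus $\gtrsim\epsilon$. So $r(\kappa,\gamma)\ne0$ for small $c_1$, and Lemma 7.1 applies. ∎
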